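\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\oK}{\overline{K}}

\title[Uniform potential density]{Uniform potential density for varieties with an int-amplified endomorphism}
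\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37P55, 14G05, 14E30, 12E25}
\keywords{Potential density, Int-amplified endomorphism, Zariski dense orbit, Hilbert irreducibility}

\begin{document}

\begin{abstract}
Let $X$ be an $n$-dimensional projective variety over a number field $K$, with arbitrary singularities, and suppose that $X$ has an int-amplified endomorphism over $K$.
We prove that if $X$ has a smooth $K$-point, or is rationally connected, then its rational points become Zariski dense over an extension of $K$ whose degree is bounded in terms of $n$ alone.
In general, the least degree of such an extension equals the least degree of a smooth closed point, up to a factor depending only on $n$.
This is a uniform version of a conjecture of Jia, Shibata and Zhang.
We also show that every sufficiently large multiple of the index of $X$ is the degree of such an extension.
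\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a variety over a number field $K$.
We ask how far $K$ has to be enlarged for the rational points of $X$ to become Zariski dense.

\begin{definition}
Put
\[
\pd(X)\coloneqq\inf\{[L:K]\mid L/K \text{ is finite and } X(L)\text{ is Zariski dense in }X_L\}.
\]
Thus $X$ satisfies \textit{potential density} exactly when $\pd(X)<\infty$.
We write $e(X)$ for the minimum, and $\ind(X)$ for the greatest common divisor, of the degrees of the closed points in the smooth locus of $X$.
\end{definition}

If $X(L)$ is dense, then it contains a smooth point.
So $e(X)\leq\pd(X)$, and $\ind(X)$ divides $[L:K]$.
Our starting point is the following conjecture of Jia, Shibata and Zhang.
See \ref{notation} for the terminology.

\begin{conjecture}[{\cite[Conjecture 1.2]{JSZ}}]\label{conj}
If a projective variety $X$ over $K$ has an int-amplified endomorphism, then $\pd(X)<\infty$.
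\end{conjecture}

\begin{remark}
The closest earlier results are as follows.
\begin{enumerate}
\item The main theorem of \cite{JSZ} (Theorem 1.7 there) proves Conjecture~\ref{conj} when $\dim X\leq3$ and $X$ is $\bQ$-factorial and klt.
That paper also treats rationally connected varieties of dimension $\leq 3$, and non-uniruled varieties.
It gives no bound for $\pd(X)$.
\item A point of $X(L)$ with a dense orbit makes $X(L)$ dense.
Algebraic points with dense orbits are known to exist, in the absence of invariant rational functions, for endomorphisms of projective surfaces \cite{Xie,JXZ}, for endomorphisms of abelian varieties \cite{GS}, for $1$-cohomologically hyperbolic maps \cite{MW}, and for birational maps with $d_1>d_3$ \cite{MX}.
They also exist near a fixed point with multiplicatively independent multipliers \cite{ABR}.
These results do not cover a general int-amplified endomorphism.
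\end{enumerate}
\end{remark}

The purpose of this paper is to bound $\pd(X)$.
We first construct dense orbits over fields of prescribed degree.
This works for all rational maps of large topological degree, a class which contains the int-amplified endomorphisms (Lemma~\ref{l:large}).

\begin{theorem}\label{t:cover}
Let $X$ be a projective variety over $K$ and $f\colon X\dashrightarrow X$ a dominant rational map of large topological degree.
Suppose that there are an $m$-dimensional variety $T$ and dominant rational maps
\[
\rho\colon T\dashrightarrow X,\qquad \pi\colon T\dashrightarrow\bP^m
\]
over $K$.
Then there are an extension $L/K$ of degree $\deg\pi$ and a point of $X(L)$ with a dense $f$-orbit.
One can take $L$ linearly disjoint from any given finite extension of $K$.
\end{theorem}

If $X$ is unirational over $K$, no extension is needed.
For instance, every endomorphism of $\bP^n_{\bQ}$ of degree $>1$ has a dense orbit in $\bP^n(\bQ)$.

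For rationally connected varieties we deduce a bound which depends only on the dimension.

\begin{proposition}\label{p:rc}
For every $n\geq1$ there is an integer $c_0(n)$ with the following property.
Let $X$ be a rationally connected projective variety of dimension $n$ over a number field $K$, and $f\colon X\dashrightarrow X$ a dominant rational map of large topological degree.
Then $f$ has a dense orbit in $X(L)$ for some $L$ with $[L:K]\leq c_0(n)$.
\end{proposition}

Our main result determines $\pd(X)$, for every $X$ in Conjecture~\ref{conj}, up to a factor depending only on the dimension.
There is no assumption on the singularities.

\begin{theorem}\label{t:main}
For every $n\geq1$ there is an integer $c(n)$ with the following property.
Let $X$ be a projective variety of dimension $n$ over a number field $K$, with an int-amplified endomorphism $f$ over $K$.
Then
\[
e(X)\leq\pd(X)\leq c(n)\,e(X).
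\]
More precisely, $f$ has a dense orbit in $X(L)$ for some $L$ with $[L:K]\leq c(n)\,e(X)$.
If $X$ has a smooth $K$-point, then $L$ can be taken linearly disjoint from any given finite extension of $K$.
\end{theorem}

In particular, Conjecture~\ref{conj} holds.
The constant $c(n)$ is independent of $K$, of $f$, and of the degree of $X$ in a projective embedding, although the varieties in question do not form a bounded family.

In the last section we determine which large degrees occur.

\begin{theorem}\label{t:index}
Let $X$ be a projective variety over $K$ and $f\colon X\dashrightarrow X$ a dominant rational map of large topological degree.
For all sufficiently large integers $d$, the following are equivalent.
\begin{enumerate}
\item $\ind(X)$ divides $d$.
\item $X(L)$ is Zariski dense for some extension $L/K$ of degree $d$.
\item $f$ has a dense orbit in $X(L)$ for infinitely many linearly disjoint extensions $L/K$ of degree $d$.
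\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The factor $e(X)$ cannot be dropped.
A genus one curve with a $K$-rational divisor $D$ of degree $i>0$ has the int-amplified endomorphism sending $x$ to the point linearly equivalent to $(i+1)x-D$.
The index of genus one curves over number fields is unbounded \cite{LT}.
Elliptic curves of rank zero show that $c(1)\geq2$.
\item We do not determine the best constants, and ours are not explicit because they rely on the boundedness of Fano varieties.
In particular, we do not prove that $\pd(X)=1$ when $X$ is rationally connected and has a smooth $K$-point.
If $f$ is only defined over an extension of $K$, our bounds apply over that extension.
\end{enumerate}
\end{remark}

Here is the idea of the proof.
Let $F$ be a suitable iterate of $f$, and let $x\in X(L)$ be $\ell$-adically close to a fixed point at which $F$ is \'etale.
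Then $x$ is a smooth point of the closure $Z$ of its $F$-orbit.
Consequently $F^{-1}(x)$ has a closed point of degree at most $\deg(F|_Z)$.
If $Z\neq X$, this is exponentially smaller than $\deg F$.
On the other hand, Hilbert's irreducibility theorem on $T$ produces points $x$ all of whose preimages have degree comparable to $\deg F$.
For Theorem~\ref{t:main}, it remains to find $T$ with $\deg\pi$ bounded.
We build it from the maximal rationally connected fibration, using Birkar's boundedness theorem on the fibres and Zarhin's trick on the base.

The $\ell$-adic study of orbits near a fixed point, as a route to potential density, is due to Amerik, Bogomolov and Rovinsky \cite{ABR}.
Imposing local conditions by means of Hilbert irreducibility for a projection to affine space follows Xie \cite[Section 3]{Xie}; see also \cite[Section 2]{MX}.

\section{Preliminaries}

\begin{setup}\label{notation}
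\textbf{Notation and Terminology}
\begin{enumerate}
\item Varieties are geometrically integral.
Maps between varieties over $K$ are defined over $K$ unless we say otherwise.
The variety $X$ always has dimension $n\geq1$.
\item A variety is \textit{rationally connected} if a smooth projective model of it is rationally connected over an algebraic closure of the ground field.
\item A normal projective variety over $\oK$ is \textit{Q-abelian} if it has a finite cover by an abelian variety which is \'etale in codimension one.
\item A surjective endomorphism $f$ of a projective variety is \textit{int-amplified} if $f^*H-H$ is ample for some ample Cartier divisor $H$.
\item For a dominant rational map $f\colon X\dashrightarrow X$, a point $x$ has a \textit{dense orbit} if $f$ is defined successively at $x,f(x),f^2(x),\dots$ and the set $O_f(x)$ of these points is Zariski dense.
\item Let $X$ be projective, $H$ an ample divisor, and $\Gamma_f\subseteq X\times X$ the closure of the graph of $f$, with first and second projections $p$ and $q$.
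For $0\leq r\leq n$ put
\[
\deg_r(f)\coloneqq\bigl((q^*H)^r\cdot(p^*H)^{n-r}\bigr),\qquad
d_r(f)\coloneqq\lim_{k\to\infty}\deg_r(f^k)^{1/k}.
\]
The \textit{dynamical degrees} $d_r(f)$ exist, and depend neither on $H$ nor on the birational model \cite{DS,Dang}.
We say that $f$ has \textit{large topological degree} if $d_r(f)<\deg f$ for all $r<n$.
\end{enumerate}
\end{setup}

\begin{setup}\label{quoted}
The proof of Theorem~\ref{t:cover} uses three known results.
\begin{enumerate}
\item[(A)] \textit{Periodic points} (\cite{Guedj}, \cite[Theorem 1.1]{DNT}).
A dominant rational self-map $f$ of large topological degree of a smooth complex projective variety has a repelling periodic point $y$.
In particular, some iterate $f^a$ is defined and \'etale at $y$, and has $y$ as an isolated fixed point.
If the variety and $f$ are defined over $K$, then $y$ is defined over $\oK$, since it is isolated.
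\item[(B)] \textit{Interpolation} (\cite[Theorem 1]{Poonen}, refining work of Bell).
Let $\ell\geq3$ be a prime and $u=(u_1,\dots,u_n)$.
Let $G\in\bZ_\ell\langle u\rangle^n$ be a tuple of restricted power series with $G\equiv u\pmod\ell$.
Then there is $\Phi\in\bZ_\ell\langle t,u\rangle^n$ with $\Phi(k,u)=G^k(u)$ for all integers $k\geq0$.
\item[(C)] \textit{Hilbert irreducibility with approximation} (\cite[Proposition 3.3.1 and Theorem 3.5.3]{Serre}).
Let $W\subseteq\bA^m_K$ be a dense open subset, and let $W_i\to W$ be finitely many finite \'etale morphisms from integral schemes.
Let $v$ be a place of $K$.
Then every non-empty open subset of $W(K_v)$ contains a point $w\in W(K)$ over which the fibre of each $W_i$ is the spectrum of a field.
\end{enumerate}
\end{setup}

\begin{lemma}[cf.~\cite{Meng}]\label{l:large}
An int-amplified endomorphism $f\colon X\to X$ has large topological degree.
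\end{lemma}

\begin{proof}
Choose an ample $H$ and a rational number $a>1$ such that $f^*H-aH$ is ample.
By induction, $(f^k)^*H-a^kH$ is nef for all $k$.
Hence
\[
a^{k(n-r)}\deg_r(f^k)\leq\bigl((f^k)^*H\bigr)^n=(\deg f)^k\,(H^n).
\]
So $d_r(f)\leq a^{r-n}\deg f$.
\end{proof}

The next estimate is of a familiar type (cf.~\cite{DS,MW}).
What matters is that the bound does not depend on $Z$.

\begin{lemma}\label{l:degree}
Let $X$ be a projective variety over $\oK$, and compute degrees with a very ample divisor $H$.
Let $F\colon X\dashrightarrow X$ be a dominant rational map.
Let $Z\subseteq X$ be an $r$-dimensional subvariety which meets the domain of $F$, and on which $F$ induces a dominant rational self-map.
Then $\deg(F|_Z)\leq\deg_r(F)$.
\end{lemma}

\begin{proof}
Let $\Gamma=\Gamma_F$, and let $\widetilde Z\subseteq\Gamma$ be the closure of the graph of $F|_Z$.
Take a finite morphism $\lambda\colon X\to\bP^n$ with $\lambda^*\cO(1)\cong\cO(H)$.
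Put $\mu=\lambda\circ p\colon\Gamma\to\bP^n$ and $Z_0=\lambda(Z)$.
Then $\deg Z_0\leq(H^r\cdot Z)$.
The morphism $\mu$ is quasi-finite over the domain of $F$.
So $\widetilde Z$ is an irreducible component of $\mu^{-1}(Z_0)$, of the expected dimension $r$.

The graph of $\mu$ is a regular embedding $\Gamma\to\Gamma\times\bP^n$, and its normal bundle $\mu^*T_{\bP^n}$ is globally generated.
Intersect it with $\Gamma\times Z_0$.
Every distinguished variety contributes a non-negative cycle \cite[Theorem 12.1(a)]{Fulton}, and the proper component $\widetilde Z$ contributes a positive integral multiple of itself \cite[Section 7.1]{Fulton}.
The total intersection class is $(\deg Z_0)(p^*H)^{n-r}\cap[\Gamma]$.
Since $q^*H$ is nef, we obtain
\[
\deg(F|_Z)\,(H^r\cdot Z)=\bigl((q^*H)^r\cdot\widetilde Z\bigr)\leq(\deg Z_0)\deg_r(F)\leq(H^r\cdot Z)\deg_r(F).\qedhere
\]
\end{proof}

\section{Dense orbits over small fields: Proof of Theorem~\ref{t:cover}}

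In this section $X$ is a smooth projective variety over $K$, with a very ample divisor $H$, and $f\colon X\dashrightarrow X$ has large topological degree.
By \ref{quoted}(A), we can fix $y\in X(\oK)$ and $a\geq1$ such that $f^a$ is defined and \'etale at $y$, and $f^a(y)=y$.

\begin{lemma}[cf.~\cite{ABR,Poonen}]\label{l:disc}
Let $K_1/K$ be a finite extension with $y\in X(K_1)$.
There are a prime $\ell$, an embedding $K_1\hookrightarrow\bQ_\ell$, an open neighbourhood $\Omega\subseteq X(\bQ_\ell)$ of $y$, and an integer $N_0\geq1$, such that the following hold for $F=f^N$ whenever $N$ is a positive multiple of $N_0$.
\begin{enumerate}
\item $F$ is defined and \'etale at every point of $\Omega$, and $F(\Omega)\subseteq\Omega$.
\item For $x\in\Omega$ and a closed subset $Y\subseteq X_{\bQ_\ell}$, either $F^k(x)\in Y$ for all $k\geq0$, or this holds for only finitely many $k$.
\end{enumerate}
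\end{lemma}

\begin{proof}
Choose an affine neighbourhood $U\subseteq X_{K_1}$ of $y$ on which $f^a$ is defined and \'etale, and local parameters $z=(z_1,\dots,z_n)$ at $y$.
Let $J\in\GL_n(K_1)$ be the matrix of the differential of $f^a$ at $y$.
Infinitely many primes split completely in $K_1$.
So we can choose $\ell\geq3$ and $K_1\hookrightarrow\bQ_\ell$ with $J\in\GL_n(\bZ_\ell)$.

Now $z$ is an $\ell$-adic analytic chart at $y$, in which $f^a$ is a convergent power series $Jz+O(z^2)$.
Put $u=\ell^{-j}z$ and $\Omega=\{u\in\bZ_\ell^n\}$.
For $j$ large, we have $\Omega\subseteq U(\bQ_\ell)$, and the regular functions on $U_{\bQ_\ell}$ restrict to elements of $\bQ_\ell\langle u\rangle$.
Also, $f^a$ is then given by an element of $\bZ_\ell\langle u\rangle^n$ congruent to $Ju$ modulo $\ell$.
Let $b$ be the order of $J$ modulo $\ell$, and put $N_0=ab$.
Assertion (1) follows.

Apply \ref{quoted}(B) to $F$.
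For a regular function $h$ on $U_{\bQ_\ell}$, the numbers $h(F^k(x))$ are the values at $t=k$ of an element of $\bQ_\ell\langle t\rangle$.
By Strassmann's theorem, this element is zero or has finitely many zeros in $\bZ_\ell$.
This gives (2).
\end{proof}

\begin{setup}\label{data}
Fix data as in Lemma~\ref{l:disc} and one such iterate $F=f^N$.
We regard $K$ as a subfield of $\bQ_\ell$, so that $\bQ_\ell=K_v$ for a place $v$ of $K$.
Let $V\subseteq X$ be a dense open subset over which $q\colon\Gamma_F\to X$ is finite and \'etale.
Its degree is $\deg F$.
Put
\[
\Delta(F)\coloneqq\max_{0\leq r<n}\deg_r(F).
\]
Since $f$ has large topological degree,
\begin{equation}\label{eq:gap}
\Delta(f^N)/\deg(f^N)\longrightarrow0\qquad(N\to\infty).
\end{equation}
\end{setup}

The following criterion is the key step.

\begin{lemma}\label{l:criterion}
In the situation of \ref{data}, let $L/K$ be a finite extension with a $K$-embedding $L\hookrightarrow\bQ_\ell$, and let $x\in V(L)\cap\Omega$.
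Suppose that every closed point of $q^{-1}(x)$ has degree greater than $\Delta(F)$ over $L$.
Then $O_F(x)$ is Zariski dense.
Moreover, for every dense open $U\subseteq X$, some point of $O_F(x)$ has a dense $f$-orbit contained in $U$.
\end{lemma}

\begin{proof}
We work over $L$.
Let $Z$ be the Zariski closure of $O_F(x)$, and put $r=\dim Z$.
Some irreducible component of $Z$ contains $F^k(x)$ for infinitely many $k$, and hence for all $k$ by Lemma~\ref{l:disc}(2).
So $Z$ is irreducible.
As its $L$-points are dense, it is geometrically integral.
The map $F$ sends $O_F(x)$ into itself and is \'etale at $x$.
It therefore induces a dominant rational self-map of $Z$.

We claim that $Z$ is smooth at $x$.
Choose $k$ such that $F^k(x)$ is a smooth point of $Z$, and an open neighbourhood $O$ of $x$ on which $F^k$ is defined and \'etale.
The scheme $(F^k|_O)^{-1}(Z)$ is \'etale over $Z$, so it is smooth of dimension $r$ at $x$.
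It contains the $r$-dimensional variety $Z\cap O$, which passes through $x$.
Hence the two coincide near $x$, and the claim follows.

Let $Z^\circ$ be the smooth locus of $Z\cap V$.
We have just seen that $x\in Z^\circ$.
The scheme $q^{-1}(Z^\circ)$ is finite and \'etale over $Z^\circ$.
Thus it is smooth, and its irreducible components are disjoint and finite \'etale over $Z^\circ$.
Let $\widetilde Z\subseteq\Gamma_F$ be the closure of the graph of $F|_Z$.
Then $\widetilde Z\cap q^{-1}(Z^\circ)$ is closed in $q^{-1}(Z^\circ)$ and irreducible of dimension $r$, so it is one of these components.
Its degree over $Z^\circ$ is $\deg(F|_Z)$.
Taking its fibre over $x$, we find a closed point of $q^{-1}(x)$ of degree at most $\deg(F|_Z)$.
By Lemma~\ref{l:degree}, $\deg(F|_Z)\leq\deg_r(F)$.
Our hypothesis now forces $r=n$.

For the last assertion, let $U'$ be the dense open set of points $z$ such that $z,f(z),\dots,f^{N-1}(z)$ lie successively in $U$ and in the domain of $f$.
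By Lemma~\ref{l:disc}(2) and the density of $O_F(x)$, there is $k_0$ with $F^k(x)\in U'$ for all $k\geq k_0$.
The point $F^{k_0}(x)$ has the required property.
\end{proof}

\begin{lemma}\label{l:hilbert}
In the situation of \ref{data}, let $T$ be a smooth variety over $K$ of dimension $m\geq1$, and $\rho\colon T\to X$ a morphism whose image meets $V$.
Assume that
\begin{enumerate}
\item some point of $T(\bQ_\ell)$ maps into $\Omega$; and
\item every irreducible component of $\rho^{-1}(V)\times_{X,q}\Gamma_F$ has degree greater than $\Delta(F)$ over $T$.
\end{enumerate}
Let $\pi\colon T\dashrightarrow\bP^m$ be dominant, and let $K'/K$ be finite.
Then there are an extension $L/K$ of degree $\deg\pi$, linearly disjoint from $K'$, and a point $x\in V(L)$ satisfying the hypotheses of Lemma~\ref{l:criterion}.
\end{lemma}

\begin{proof}
Choose dense open subsets $T^\circ\subseteq\rho^{-1}(V)$ and $W\subseteq\bA^m$ such that $\pi\colon T^\circ\to W$ is finite and \'etale.
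The points of $T(\bQ_\ell)$ which map into $\Omega$ form a non-empty open set.
It is Zariski dense because $T$ is smooth.
So its intersection $\Omega_T$ with $T^\circ(\bQ_\ell)$ is non-empty.
Since $\pi$ is \'etale, $\pi(\Omega_T)$ is open in $W(\bQ_\ell)$.

Let $T_1,\dots,T_j$ be the irreducible components of $T^\circ\times_{X,q}\Gamma_F$.
These schemes, as well as $T^\circ$ and $T^\circ_{K'}$, are integral and finite \'etale over $W$.
By \ref{quoted}(C), there is $w\in W(K)\cap\pi(\Omega_T)$ over which all of them have integral fibres.

Write $\pi^{-1}(w)=\Spec L$, and let $x\in V(L)$ be the image of this point under $\rho$.
Then $[L:K]=\deg\pi$, and $L\otimes_KK'$ is a field.
A point of $\Omega_T$ over $w$ gives a $K$-embedding $L\hookrightarrow\bQ_\ell$ under which $x\in\Omega$.
Finally, $q^{-1}(x)$ is the disjoint union of the fibres of the $T_i$ over $w$.
The $i$-th fibre is a single point of degree $\deg(T_i/T^\circ)>\Delta(F)$ over $L$.
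\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cover}]
By the last assertion of Lemma~\ref{l:criterion}, the orbit we construct can be placed in any given dense open subset.
So we may replace $X$ by a smooth projective model.
We may also assume that $T$ is smooth and projective and that $\rho$ is a morphism.
Then $\rho$ is surjective.
Choose a finite extension $K_1/K$ and a point of $T(K_1)$ lying over $y$, and apply Lemma~\ref{l:disc} to $K_1$.
Condition (1) of Lemma~\ref{l:hilbert} then holds.

Let $E$ be the algebraic closure of $\oK(X)$ in $\oK(T)$, and put $s=[E:\oK(X)]$.
For $F=f^N$, regard $M=\oK(\Gamma_F)$ as an extension of $\oK(X)$ via $q$.
The algebra $M\otimes_{\oK(X)}E$ is a product of fields $M_i$.
Each of them contains $M$, so $[M_i:E]\geq(\deg F)/s$.
The extension $\oK(T)/E$ is regular, so each $M_i\otimes_E\oK(T)$ is a field.
Thus every geometric component of $\rho^{-1}(V)\times_{X,q}\Gamma_F$ has degree at least $(\deg F)/s$ over $T$.
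The same then holds for the components over $K$.

The number $s$ does not depend on $N$.
By \eqref{eq:gap}, we can choose a multiple $N$ of $N_0$ with $(\deg F)/s>\Delta(F)$.
The theorem follows from Lemmas~\ref{l:hilbert} and~\ref{l:criterion}.
\end{proof}

\section{Rationally connected varieties: Proof of Proposition~\ref{p:rc}}

Birkar \cite[Theorem 1.1]{Birkar} proved that terminal Fano varieties of a given dimension $j$ form a bounded family.
We use this in the following standard form.
There are integers $a_j,b_j\geq1$ such that, for every terminal Fano variety $\Phi$ of dimension $j$ over an algebraically closed field of characteristic zero, the divisor $-a_jK_\Phi$ is Cartier and very ample, and $(-a_jK_\Phi)^j\leq b_j$.
These integers do not depend on the field, since each $\Phi$ is defined over a subfield which embeds into $\bC$.

The next lemma is presumably known to experts.
A similar induction along Mori fibre spaces appears in the work of Prokhorov and Shramov on the Jordan property \cite{PS}.

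\begin{lemma}\label{l:rc}
For every $m\geq0$ there is an integer $c_0(m)$ with the following property.
Every rationally connected variety $R$ of dimension $m$ over a field $k$ of characteristic zero has a dominant rational map $R\dashrightarrow\bP^m$ over $k$ of degree at most $c_0(m)$.
\end{lemma}

\begin{proof}
Put $c_0(0)=1$ and $c_0(m)=\max_{1\leq j\leq m}b_j\,c_0(m-j)$.
We use induction on $m$.
Let $m\geq1$, and assume that $R$ is smooth and projective.
Then $K_R$ is not pseudo-effective.
So a minimal model program over $k$ ends with a Mori fibre space $R'\to S$, where $R'$ is terminal (\cite[Corollary 1.3.3]{BCHM}; see \cite{Prokhorov} for non-closed fields).

The generic fibre $\Phi$ is a variety over $k(S)$ of some dimension $j\geq1$, and it is geometrically a terminal Fano variety.
The divisor class $-a_jK_\Phi$ is defined over $k(S)$.
It is Cartier and very ample, because both properties can be checked over the algebraic closure.
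A general linear projection gives a finite morphism $\Phi\to\bP^j_{k(S)}$ of degree at most $b_j$.
This is a dominant rational map $R\dashrightarrow\bP^j\times S$ of the same degree.
The variety $S$ is rationally connected of dimension $m-j$, so the induction hypothesis applies to it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:rc}]
Apply Theorem~\ref{t:cover} with $T=X$ and with the map $\pi$ given by Lemma~\ref{l:rc}.
\end{proof}

\section{Int-amplified endomorphisms: Proof of Theorem~\ref{t:main}}

We first recall the structure of the maximal rationally connected (MRC) fibration.
This is a combination of results of Nakayama and Meng.

\begin{lemma}\label{l:mrc}
Let $X$ be a normal projective variety over $K$ with an int-amplified endomorphism $f$.
Then there is a dominant rational map $X\dashrightarrow Y$ over $K$, with rationally connected generic fibre, such that $Y$ is normal and projective and $Y_{\oK}$ is a point or a Q-abelian variety.
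\end{lemma}

\begin{proof}
We take Nakayama's special MRC fibration \cite[Theorem 4.18]{Nakayama}.
It is the model of the MRC fibration of a resolution of $X_{\oK}$ whose base $Y$ is the normalisation of the subvariety of the Chow variety of $X_{\oK}$ swept out by the closures of the general fibres.
The MRC fibration is unique, so this subvariety and the rational map to it are invariant under $\Gal(\oK/K)$.
Hence $Y$ and $X\dashrightarrow Y$ are defined over $K$.

Assume that $\dim Y>0$, and work over $\oK$.
By \cite[Corollary 1.4]{GHS}, $Y$ is not uniruled.
By \cite[Theorem 4.19]{Nakayama}, $f$ descends to a surjective endomorphism $f_Y$ of $Y$.
Then $f\times f_Y$ restricts to an endomorphism of the graph of $X\dashrightarrow Y$.
Being int-amplified lifts along equivariant generically finite surjective morphisms, and descends along equivariant surjective morphisms \cite[Lemmas 3.4 and 3.5]{Meng}.
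So $f_Y$ is int-amplified.
Finally, a non-uniruled normal projective variety with an int-amplified endomorphism is Q-abelian \cite[Theorem 1.9]{Meng}.
\end{proof}

A priori, an abelian variety covering $Y_{\oK}$ is defined only over an extension of uncontrolled degree.
We descend such a cover to $K$ by means of a tangential base point, in the sense of Deligne.

\begin{lemma}\label{l:descent}
Let $Y$ be a normal projective variety over $K$ such that $Y_{\oK}$ is Q-abelian.
Suppose that $K(Y)$ has a $K$-embedding into $K((t))$.
Then there are an abelian variety $A$ over $K$ and a finite surjective morphism $A\to Y$ over $K$.
\end{lemma}

\begin{proof}
Let $A_1\to Y_{\oK}$ be a finite cover by an abelian variety, \'etale in codimension one.
Let $M$ be the normal closure of $\oK(A_1)$ over $K(Y)$.
The cover is defined over a finite extension of $K$, so $M$ is the compositum of finitely many conjugates of $\oK(A_1)$.
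Each conjugate is finite over $\oK(Y)$ and unramified at all prime divisors of $Y_{\oK}$.
Therefore the normalisation $A_2$ of $Y_{\oK}$ in $M$ is \'etale in codimension one over $Y_{\oK}$, and hence over $A_1$.
By purity of the branch locus, $A_2\to A_1$ is \'etale.
So $A_2$ is an abelian variety, by the Serre--Lang theorem.

Put $P=\bigcup_{j\geq1}K((t^{1/j}))$.
By Puiseux's theorem, $\overline P=\oK\otimes_KP$ is an algebraic closure of $K((t))$, and $\Gal(\overline P/P)=\Gal(\oK/K)$.
The embedding $K(Y)\subseteq P$ gives $\oK(Y)\subseteq\overline P$, and we extend it to $M\subseteq\overline P$.
As $M$ is normal over $K(Y)$, it is stable under $\Gal(\overline P/P)$.
By Galois descent,
\[
M=\oK\otimes_KE,\qquad\text{where }E=M\cap P.
\]

Let $A$ be the normalisation of $Y$ in the finite extension $E$ of $K(Y)$.
Then $A_{\oK}\cong A_2$.
The field $E$ lies in some $K((t^{1/j}))$, so $A$ has a point over that field.
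Since $A$ is proper, this point specialises to a $K$-point.
Taking it as the origin makes $A$ an abelian variety over $K$.
\end{proof}

We have no bound for the degree of a polarisation on $A$.
The next lemma gets around this, at the cost of raising the dimension.

\begin{lemma}\label{l:zarhin}
Let $A$ be an abelian variety of dimension $g\geq1$ over $K$, and put $B=(A\times A^\vee)^4$.
Then there is a finite morphism $B\to\bP^{8g}$ over $K$ of degree $2^{8g}(8g)!$.
\end{lemma}

\begin{proof}
By Zarhin's trick \cite{Zarhin}, $B$ has a principal polarisation $\lambda\colon B\to B^\vee$ over $K$.
Let $\mathcal M$ be the pullback of the Poincar\'e bundle by $(\mathrm{id},\lambda)$.
This line bundle is defined over $K$.
Over $\oK$ it is the square of an ample line bundle inducing $\lambda$.
So it is globally generated, and $(\mathcal M^{8g})=2^{8g}(8g)!$.
A general choice of $8g+1$ sections over $K$ defines the morphism.
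\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Put
\[
c(n)\coloneqq\max_{0\leq g\leq n}2^{8g}\,(8g)!\;c_0(n-g).
\]
The inequality $e(X)\leq\pd(X)$ was noted in the introduction.
For the rest, replace $K$ by the residue field of a smooth closed point of degree $e(X)$.
So we may assume that $X$ has a smooth $K$-point.
The endomorphism $f$ lifts to the normalisation of $X$.
The lift is int-amplified, because ample divisors pull back to ample divisors under finite morphisms.
Hence we may also assume that $X$ is normal.

Let $X\dashrightarrow Y$ be as in Lemma~\ref{l:mrc}, and put $g=\dim Y$.
If $g=0$, we conclude by Lemma~\ref{l:rc} and Theorem~\ref{t:cover}.
Assume that $g\geq1$.

Choose local parameters at the smooth $K$-point, and send them to $n$ elements of $tK[[t]]$ which are algebraically independent over $K$.
This defines a homomorphism from the local ring at that point to $K[[t]]$.
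Its image has transcendence degree $n$, so it is injective.
Thus $K(Y)\subseteq K(X)\hookrightarrow K((t))$.
By Lemma~\ref{l:descent}, there is a finite surjective morphism $A\to Y$ from an abelian variety over $K$.
Let $B=(A\times A^\vee)^4$, and map it onto $Y$ through a projection $B\to A$.

The generic fibre of $X\dashrightarrow Y$ is geometrically integral.
So there is a variety $T$ over $K$ with
\[
K(T)=\operatorname{Frac}\bigl(K(X)\otimes_{K(Y)}K(B)\bigr).
\]
It dominates both $X$ and $B$.
Its generic fibre over $B$ is rationally connected of dimension $n-g$.
Apply Lemma~\ref{l:rc} over the field $K(B)$, and then Lemma~\ref{l:zarhin}.
We obtain dominant maps
\[
T\dashrightarrow\bP^{n-g}\times B\longrightarrow\bP^{n-g}\times\bP^{8g}
\]
over $K$, whose composite has degree at most $c(n)$.
The target is birational to $\bP^{n+7g}$, so Theorem~\ref{t:cover} completes the proof.
\end{proof}

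\section{Extensions of large degree: Proof of Theorem~\ref{t:index}}

We now apply Lemma~\ref{l:hilbert} to a curve in $X$, in place of a variety dominating $X$.

\begin{lemma}\label{l:curve}
Let $X$ be a smooth projective variety over $K$ and $S\subseteq X$ a finite set of closed points.
Let $V\subseteq X$ be a dense open subset and $V'\to V$ a finite \'etale morphism from a variety.
Then there is a smooth projective geometrically integral curve $C\subseteq X$ over $K$ which contains $S$, meets $V$, and has irreducible preimage in $V'$.
\end{lemma}

\begin{proof}
If $n=1$, take $C=X$.
Otherwise, let $H$ be very ample, and choose $j$ such that $\mathcal I_S((j-1)H)$ is globally generated.
The sections of $\mathcal I_S(jH)$ define an immersion of $X\setminus S$ into a projective space, and their differentials span the cotangent space at each geometric point of $S$.
Hence $n-1$ general sections cut out a curve $C\supseteq S$ which is smooth at $S$.
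It is smooth elsewhere by Bertini's theorem.

Recall Bertini's irreducibility theorem \cite[Theorem 3.3.1]{Laz}: if an irreducible variety maps to a projective space with $n$-dimensional image, then the preimage of a general linear subspace of codimension $n-1$ is irreducible.
Apply it to $X\setminus S$, and to the preimage of $V\setminus S$ in $V'$.
It shows that $C$ and its preimage in $V'$ are non-empty and geometrically irreducible away from $S$.
Both are of pure dimension one, so both are geometrically irreducible.
All these conditions hold on a dense open subset of an affine space of tuples of sections, and this subset has a $K$-point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:index}]
The implications (3)$\Rightarrow$(2)$\Rightarrow$(1) hold for every $d$.
We prove (1)$\Rightarrow$(3) for large $d$.

Choose a finite set $S_0$ of closed points in the smooth locus of $X$ whose degrees have greatest common divisor $i=\ind(X)$.
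Replace $X$ by a resolution which is an isomorphism over the smooth locus.
As in the proof of Theorem~\ref{t:cover}, this is harmless.
Take $y$ as in Section~3, and apply Lemma~\ref{l:disc} with $K_1=K(y)$.
By \eqref{eq:gap}, we can choose $F$ in \ref{data} with $\deg F>\Delta(F)$.

Let $S$ consist of $S_0$ and the closed point underlying $y$.
Apply Lemma~\ref{l:curve} to $S$ and to $q^{-1}(V)\to V$, obtaining a curve $C$.
The inclusion $C\to X$ satisfies condition (1) of Lemma~\ref{l:hilbert}, because $y\in C(\bQ_\ell)\cap\Omega$.
It satisfies condition (2), because the preimage of $C\cap V$ is irreducible of degree $\deg F$.

The curve $C$ has a $K$-rational divisor of degree $i$, supported on $S_0$.
Let $d\geq\max\{2,2g(C)\}$ be a multiple of $i$.
Then $C$ has a $K$-rational divisor of degree $d$, and it is base point free by Riemann--Roch.
Two general sections define a morphism $C\to\bP^1$ of degree $d$ over $K$.
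By Lemmas~\ref{l:hilbert} and~\ref{l:criterion}, $f$ has a dense orbit in $X(L)$ for an extension $L/K$ of degree $d$ which is linearly disjoint from any given finite extension $K'$.
Taking for $K'$ the compositum of the fields already found, we obtain infinitely many linearly disjoint such extensions.
\end{proof}

\end{document}
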